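\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\calX}{\mathcal{X}}

\title{Infinitely generated homology of $\IA_n$ in degree $n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\IA_n$ and $\IO_n$ be the kernels of the maps from $\Aut(F_n)$ and $\Out(F_n)$ to $GL_n(\Z)$. The homology of $\IO_n$ is known to be infinitely generated in the top degree $2n-4$, and the question of what happens in lower degrees is a long-standing one. We prove that for every $n\geq 3$, the homology of both groups in degree $n-1$ is infinite-dimensional over every field. In particular, neither group is of type $\FP_{n-1}$. The classes are detected by a transfer operation on Outer space reminiscent of higher string topology operations, which we evaluate on a torus of graphs.
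\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Magnus \cite{Magnus} proved in the 1930s that the Torelli groups
\[
\IA_n=\ker\big(\Aut(F_n)\to GL_n(\Z)\big),\qquad
\IO_n=\ker\big(\Out(F_n)\to GL_n(\Z)\big)
\]
are finitely generated. Their higher finiteness properties have been much harder to determine. Vogtmann \cite{Vogtmann} asked which of their homology groups are finitely generated; see also \cite[Question~35]{BV}. Smillie and Vogtmann \cite{SV} used Euler characteristics to show, for many $n$, that the total homology is not finitely generated, and Krsti\'c and McCool \cite{KM} showed that $\IA_3$ is not finitely presented. The strongest result in this direction is due to Bestvina, Bux and Margalit \cite{BBM}. They proved that for $n\geq 3$ the group $\IO_n$ has cohomological dimension $2n-4$, and that $H_{2n-4}(\IO_n;\Z)$ and $H_{2n-3}(\IA_n;\Z)$ are infinitely generated. In the positive direction, Day and Putman \cite{DP} proved that $H_2(\IA_n;\Z)$ is finitely generated as a $GL_n(\Z)$-module, and Ershov \cite{Ershov} has recently proved that certain groups between $\IA_n$ and $\Aut(F_n)$ are finitely presented. To our knowledge, no homology group of $\IO_n$ below the top one has been shown to be infinitely generated, and it has remained open for every $n\geq4$ whether $\IO_n$ is of type $\FP_{2n-5}$.

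We show that it is not, and that finite generation already fails at about half the cohomological dimension. Fix a basis $a,x_1,\ldots,x_{n-1}$ of $F_n$, and let $K\cong\Z^{n-1}$ be the span of the $x_i$ in the abelianization. We regard $K$ as a subgroup of $GL_n(\Z)$ by letting $v\in K$ act as the transvection which fixes $K$ and sends $a$ to $a+v$.

\begin{theorem}\label{thm:main}
Let $n\geq 3$, and let $\kk$ be an integral domain. Then each of $H_{n-1}(\IA_n;\kk)$ and $H_{n-1}(\IO_n;\kk)$ contains a free $\kk[K]$-module of rank one. In particular, these homology groups have infinite rank over $\kk$.
\end{theorem}

For $n=3$ this recovers the known failure of finite generation in degree $2$. For $n\geq 4$ it lowers the least degree in which infinite generation is known from $2n-4$ to $n-1$. We make no claim about the homology of $\IO_n$ in the other degrees between $2$ and $2n-5$. The theorem marks a difference from the Torelli groups $\mathcal I_g$ of closed surfaces. Gaifullin has shown that $H_k(\mathcal I_g;\Z)$ is infinitely generated for $2g-3\leq k\leq 3g-6$ \cite{Ga1} and finitely generated for $k\leq g-2$ \cite{Ga2}, and also that $H_2(\mathcal I_3;\Z)$ is finitely generated \cite{Ga3}. So the statement of Theorem~\ref{thm:main} has no direct analogue in degree $g-1$.

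The general idea of detecting classes by a transfer comes from Lahtinen's work \cite{La} on string topology of classifying spaces. There, homology classes of the holomorph $F_N\rtimes\Aut(F_N)$ are detected by push-pull operations. These operations are computed on abelian subgroups acting on strings of graphs, and they vanish on classes coming from lower rank. For the circle group they factor through the homology of $\Z^N\rtimes GL_N(\Z)$ \cite[section~8]{La}, so they cannot see the Torelli group. The operation we construct is a secondary one. With $N=n-1$, Outer space carries a period map to $\R^N$, which generalizes the relative position of the two marked points of a graph in its Jacobian. It also carries a circle-valued area function, and this function vanishes whenever the period does. The two functions together give a cocycle of degree $N$, and our operation is the transfer of this cocycle along a $K$-covering. We evaluate it on an $N$-torus of graphs made from a string of circles. This torus does not lie in the Torelli group, but a vanishing result for classes coming from lower rank lets us lift a suitable multiple of it.

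The proofs use no results from \cite{La}. The period map is part of the standard theory of Jacobians of graphs \cite{BHN,MZ}, and the area function is a version for graphs of Harris's harmonic volume \cite{Harris}; compare \cite{Zharkov}. For $n=3$ our torus is the one used in \cite{BBM}. The device of fixing a homology class by a lift of a transvection which centralizes its support is familiar from the study of surfaces; see for example \cite{Ga2}.

\begin{example}
Let $n=4$ and $w=[x_1,x_2]$. The automorphisms fixing $x_1$ and $x_2$ and given by
\[
x_3\longmapsto w^{-j}x_3w^{j},\qquad a\longmapsto w^{i}\,a\,x_3^{k}\,w^{j}
\]
form a copy of $\Z^3$ in the group $\Gamma\leq\Out(F_4)$ generated by $\IO_4$ and $a\mapsto ax_3$. Let $T\in H_3(\Gamma;\Z)$ be its fundamental class, and let $T'$ be the conjugate of $T$ by $a\mapsto ax_1$. Then $T'-T$ is the image of a class in $H_3(\IO_4;\Z)$, and the translates of that class under $K\cong\Z^3$ are linearly independent. Thus the four-dimensional group $\IO_4$ is not of type $\FP_3$.
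\end{example}

The operation is constructed in section~\ref{sec:transfer}. Section~\ref{sec:vanishing} contains the vanishing result and the construction of the homology classes. In section~\ref{sec:prelim} we realize the torus by a family of graphs, and in section~\ref{sec:torus} we evaluate the operation on it. Section~\ref{sec:applications} contains the proof of Theorem~\ref{thm:main} and some consequences.

\subsection*{Notation and conventions}
We fix $n\geq 3$ and an integral domain $\kk$, in which all homology and cohomology has coefficients unless others are indicated. We write $N=n-1$, $F=F_n$ and $H=F^{\mathrm{ab}}=\Z a\oplus K$. Commutators are $[g,h]=ghg^{-1}h^{-1}$, and $w=[x_1,x_2]$. Automorphisms are composed from right to left.

The transvection corresponding to $v\in K$ is denoted by $t^v$, and $t_i=t^{x_i}$, so that $\kk[K]=\kk[t_1^{\pm1},\ldots,t_N^{\pm1}]$. For $L\leq K$, let $\Gamma(L)$ be the preimage of $L$ in $\Out(F)$. Thus $\Gamma(0)=\IO_n$, and conjugation makes $H_*\Gamma(L)$ into a $\kk[K]$-module. We let $K'$ be the span of $x_3,\ldots,x_N$. The fundamental class of $\Z^d$ is written $[\Z^d]$.

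\section{The transfer theorem}\label{sec:transfer}

In this section we construct the operation which detects our classes. We begin with the two functions on which it is based.

Let $\calX$ be Outer space, with no normalization of volume. A point of $\calX$ is a finite connected metric graph $G$ without separating edges, together with a marking, that is, an isomorphism $\mu\colon F\to\pi_1G$ given up to conjugation. Bivalent vertices may be added or removed at will. The space $\calX$ is a locally finite union of closed cells. A cell is obtained from a marked graph by letting the edge lengths range over all non-negative values for which the edges of length zero form a forest; this forest is then collapsed. The group $\Out(F)$ acts by $\sigma\cdot(G,\mu)=(G,\mu\sigma^{-1})$. By Culler and Vogtmann \cite{CV}, the space $\calX$ is contractible and the action is properly discontinuous. The group $\IO_n$ is torsion free \cite{BT}, so $\Gamma(K)$ is torsion free and acts freely. Put
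\[
Y=\calX/\IO_n .
\]
Then $K$ acts on $Y$ by deck transformations. For $L\leq K$ the quotient $Y/L$ is a classifying space for $\Gamma(L)$, and the action of $K$ on $Y/L$ induces the conjugation action on $H_*\Gamma(L)$.

Given $(G,\mu)$, identify $H$ with $H_1(G;\Z)$ by $\mu$. Give $C_1(G;\R)$ the inner product in which distinct edges are orthogonal and $\langle e,e\rangle$ is the length of $e$. The \emph{period} of $G$ is the unique vector $\varpi(G)\in K\otimes\R$ such that
\[
a+\varpi(G)\ \perp\ K .
\]
We write $\varpi_1,\ldots,\varpi_N$ for its coordinates in the basis $x_1,\ldots,x_N$. The period depends only on the image of $G$ in $Y$, and
\begin{equation}\label{eq:equivariance}
\varpi(t^vy)=\varpi(y)+v\qquad(y\in Y,\ v\in K).
\end{equation}

Let $\xi=(\xi_1,\xi_2)\colon H\to\Z^2$ be given by the coefficients of $x_1$ and $x_2$ in the basis $a,x_1,\ldots,x_N$. For $i=1,2$, let $u_i\in H_1(G;\R)$ be the cycle with $\langle u_i,z\rangle=\xi_i(z)$ for all $z\in H$. For an oriented edge $e$, put
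\[
\xi_G(e)=(\langle u_1,e\rangle,\langle u_2,e\rangle)\in\R^2 .
\]
Consider the Heisenberg group $\R^2\times\R$ with product
\[
(p,\alpha)(p',\alpha')=\big(p+p',\ \alpha+\alpha'+\tfrac12\det(p,p')\big).
\]
Sending $e$ to $(\xi_G(e),0)$ defines a homomorphism from the edge-path groupoid of $G$ to this group, and hence a homomorphism from $F$, well defined up to conjugation. An element $\gamma\in F$ with $\xi(\gamma)=0$ is sent to a central element $(0,A_G(\gamma))$. Geometrically, $A_G(\gamma)$ is the signed area of the closed polygon traced by $\gamma$ in $\R^2$. The function $A_G$ is additive and invariant under conjugation, and $A_G([g,h])=\det(\xi(g),\xi(h))$. In particular,
\begin{equation}\label{eq:area}
A_G([F,F])\subset\Z\qquad\text{and}\qquad A_G(w)=1 .
\end{equation}
It follows that the \emph{area}
\[
\psi(G)=A_G(a)\bmod\Z\ \in\R/\Z
\]
can be computed from any element of $F$ with homology class $a$. It therefore depends only on the image of $G$ in $Y$.

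Both $\varpi$ and $\psi$ are continuous. Indeed, on a closed cell the inner product on $H_1(G;\R)$ is positive definite and depends continuously on the edge lengths, and $A_G(a)$ is a fixed polynomial in the vectors $\xi_G(e)$. Collapsing edges of length zero changes neither function, since $\xi_G$ vanishes on such edges.

Let $Y_+=\{y\in Y\mid\varpi_1(y)>0\}$, and consider the map
\[
f=(\varpi_2,\ldots,\varpi_N,\psi)\colon Y_+\longrightarrow\R^{N-1}\times\R/\Z
\]
and the point $*=(0,\ldots,0,\tfrac12)$ of its target. We will count solutions of $f=*$. Recall that a map between oriented $N$-manifolds has a degree over any point whose preimage is compact, and that this degree is unchanged by homotopies in which the total preimage of the point is compact \cite[section~VIII.4]{Dold}. The operation takes values in the rings of Laurent series
\[
\Lambda=\kk[t_2^{\pm1},\ldots,t_N^{\pm1}]((t_1^{-1}))
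\qquad\text{and}\qquad
\Lambda'=\kk[t_2^{\pm1}]((t_1^{-1})).
\]
Both are integral domains, and $\kk[K]\subset\Lambda$. Let $\varepsilon\colon\Lambda\to\Lambda'$ be the ring homomorphism which sets $t_3,\ldots,t_N$ equal to $1$. We regard $\Lambda'$ as a $\kk[K]$-module via $\varepsilon$.

\begin{theorem}[Transfer theorem]\label{thm:transfer}
There are $\kk[K]$-linear maps
\[
\Phi\colon H_N(\IO_n)\longrightarrow\Lambda
\qquad\text{and}\qquad
\Phi'\colon H_N(\Gamma(K'))\longrightarrow\Lambda'
\]
with the following properties.
\begin{enumerate}
\item If $i\colon\IO_n\to\Gamma(K')$ is the inclusion, then $\Phi'i_*=\varepsilon\Phi$.
\item Let $M\to M/K'$ be a regular $K'$-covering of a closed oriented $N$-manifold, let $j\colon M\to Y$ be a $K'$-equivariant map, and put $M_+=j^{-1}(Y_+)$. Then the preimage of $*$ under $fj\colon M_+\to\R^{N-1}\times\R/\Z$ is compact, and the degree of $fj$ over $*$, read in $\kk$, is the coefficient of $t_1^0t_2^0$ in $\Phi'(j_*[M/K'])$.
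\end{enumerate}
\end{theorem}

The proof rests on the following property of graphs.

\begin{proposition}\label{prop:wall}
If $\varpi(G)=0$, then $\psi(G)=0$.
\end{proposition}

\begin{proof}
The hypothesis says that $a\perp K$. Since $H=\Z a\oplus K$, we get
\begin{equation}\label{eq:divisible}
\langle a,z\rangle\in\Z\cdot\langle a,a\rangle\qquad\text{for all }z\in H_1(G;\Z).
\end{equation}
Orient the edges so that the cycle $a$ has non-negative coefficients. Its support then contains a directed embedded circle $\gamma$. We have $0<\langle a,\gamma\rangle\leq\langle a,a\rangle$, and equality holds on the right only if $a=\gamma$ as chains. So $a=\gamma$ by \eqref{eq:divisible}.

Suppose that two distinct vertices of $\gamma$ are joined by a path which uses no edge of $\gamma$. Closing up the path by a directed arc of $\gamma$ gives an integral cycle $z$ for which $\langle a,z\rangle$ is the length of that arc. This contradicts \eqref{eq:divisible}. Thus the vertices of $\gamma$ lie in distinct components of the graph obtained by removing the open edges of $\gamma$. Summing the cycle condition over each such component, we see that every real cycle has the same coefficient on all edges of $\gamma$.

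For the cycle $u_i$ this common coefficient is zero, because $\langle u_i,\gamma\rangle=\xi_i(a)=0$. Hence $\xi_G$ vanishes on every edge of $\gamma$, and $A_G(\gamma)=0$. As the loop $\gamma$ has homology class $a$, we conclude that $\psi(G)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $C=f^{-1}(*)\subset Y_+$. By Proposition~\ref{prop:wall},
\[
C=\{y\in Y\mid \varpi_1(y)\geq0,\ \ \varpi_2(y)=\cdots=\varpi_N(y)=0,\ \ \psi(y)=\tfrac12\},
\]
so $C$ is closed in all of $Y$. Pulling back the local orientation class at $*$ along $f$ and applying excision, we obtain a class in
\[
H^N(Y_+,Y_+\setminus C)\cong H^N(Y,Y\setminus C).
\]
Represent it by a singular cocycle $\kappa$ on $Y$ which vanishes on all simplices missing $C$. For a singular $N$-simplex $\Delta$ of $Y$, put
\[
\Phi(\Delta)=\sum_{v\in K}\kappa(t^{-v}\Delta)\,t^v .
\]
If $\kappa(t^{-v}\Delta)\neq0$, then by \eqref{eq:equivariance} some point $y$ in the image of $\Delta$ satisfies $v_1\leq\varpi_1(y)$ and $v_l=\varpi_l(y)$ for $l\geq2$. So $v_1$ is bounded above and $v_2,\ldots,v_N$ are bounded, and the sum lies in $\Lambda$. The resulting map $\Phi\colon C_N(Y)\to\Lambda$ is $\kk[K]$-linear and vanishes on boundaries. Since $C_*(Y/K')=C_*(Y)\otimes_{\kk[K']}\kk$, the composite $\varepsilon\Phi$ descends to a map $\Phi'\colon C_N(Y/K')\to\Lambda'$, which also vanishes on boundaries. The induced maps on homology satisfy (1).

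For (2), the map $(\varpi_3,\ldots,\varpi_N)\circ j\colon M\to K'\otimes\R$ is equivariant and $M/K'$ is compact, so this map is proper. The closed set $j^{-1}(C)$ lies in one of its fibres and is therefore compact. Choose a finite chain $D$ in $M$ lifting a fundamental cycle of $M/K'$. The coefficient in question is
\[
\sum_{v\in K'}(j^*\kappa)(t^{-v}D).
\]
The sum of all the $t^{-v}D$ is a locally finite fundamental cycle of $M$. So the expression above is the value of $j^*\kappa$ on the orientation class in
\[
H_N(M,M\setminus j^{-1}C)\cong H_N(M_+,M_+\setminus j^{-1}C).
\]
By the definition of $\kappa$, this is the degree of $fj$ over $*$.
\end{proof}

\section{A vanishing result}\label{sec:vanishing}

This section is purely algebraic. We show that $t_1-1$ annihilates certain classes once a generator has been added to the free group, and we use this to produce classes in $H_N(\IA_n)$.

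For $2\leq m\leq N$, let $B_m=\langle x_1,\ldots,x_m\rangle\leq F$ and $K_m=B_m^{\mathrm{ab}}$. Let $Q_m$ be the group of automorphisms $\sigma$ of $B_m*\langle a\rangle$ such that
\begin{itemize}
\item $\sigma(B_m)=B_m$, the induced map on $K_m$ is the identity, and $\sigma(x_1)=x_1$;
\item $\sigma(a)=g_\sigma\,a\,h_\sigma$ for some $g_\sigma\in[B_m,B_m]$ and $h_\sigma\in B_m$.
\end{itemize}
The elements $g_\sigma$ and $h_\sigma$ are unique, and
\begin{equation}\label{eq:cocycle}
g_{\sigma\sigma'}=\sigma(g_{\sigma'})\,g_\sigma,\qquad
h_{\sigma\sigma'}=h_\sigma\,\sigma(h_{\sigma'}).
\end{equation}
Hence $\sigma\mapsto[h_\sigma]$ is a surjective homomorphism $Q_m\to K_m$. Let $P_m$ be its kernel. Conjugation gives an action of $K_m$ on the homology of $P_m$, and of any group between $P_m$ and $Q_m$. We continue to write $t_l$ for the action of $x_l$. It is induced by the element $\theta_l\in Q_m$ which fixes $B_m$ and sends $a$ to $ax_l$. Note that $P_N\leq\IA_n$, and that the natural map $Q_N\to\Out(F)$ takes values in $\Gamma(K)$ and is compatible with the two projections to $K$.

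For $m<N$, write $y=x_{m+1}$. Define
\[
\nu\colon Q_m\times\Z\longrightarrow Q_{m+1}
\]
by letting $\nu(\sigma,k)$ agree with $\sigma$ on $B_m$ and setting
\begin{equation}\label{eq:nu}
\nu(\sigma,k)(y)=h_\sigma^{-1}\,y\,h_\sigma,\qquad
\nu(\sigma,k)(a)=g_\sigma\,a\,y^k\,h_\sigma .
\end{equation}
By \eqref{eq:cocycle}, this is a homomorphism. It covers the evident isomorphism $K_m\times\Z\to K_{m+1}$, so it restricts to a homomorphism $\nu_0=\nu(-,0)\colon P_m\to P_{m+1}$. In terms of graphs, $\nu$ inserts a circle at one end of the edge labelled $a$, and the factor $\Z$ moves that end around the new circle.

\begin{theorem}\label{thm:vanishing}
For $2\leq m<N$, the operator $t_1-1$ annihilates the image of $(\nu_0)_*\colon H_*(P_m)\to H_*(P_{m+1})$.
\end{theorem}

To prove this, we compare $\nu_0$ with the homomorphism $\iota\colon P_m\to P_{m+1}$ which extends automorphisms by fixing $y$.

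\begin{proposition}\label{prop:two-embeddings}
The homomorphisms $\iota$ and $\nu_0$ induce the same map on homology.
\end{proposition}

\begin{proof}
Form $E=B_m\rtimes P_m$, with product $(u,\sigma)(u',\sigma')=(u\sigma(u'),\sigma\sigma')$. There is a homomorphism $E\to P_{m+1}$ sending $(u,\sigma)$ to the automorphism which extends $\sigma$ by $y\mapsto u^{-1}yu$. Its composites with the two sections
\[
s_0(\sigma)=(1,\sigma),\qquad s_1(\sigma)=(h_\sigma,\sigma)
\]
of $E\to P_m$ are $\iota$ and $\nu_0$. So it suffices to show that $(s_0)_*=(s_1)_*$ as maps to $H_*(E)$.

Both sections take values in $E'=[B_m,B_m]\rtimes P_m$. For $\zeta\in H_d(P_m)$, the difference $(s_1)_*\zeta-(s_0)_*\zeta\in H_d(E')$ lies in the kernel of $H_d(E')\to H_d(P_m)$. The groups $[B_m,B_m]$ and $B_m$ are free, so the Hochschild--Serre spectral sequences of $E'$ and $E$ over $P_m$ have only two rows. In each case, the kernel of the map to $H_d(P_m)$ is therefore the term in position $(d-1,1)$ on the final page. The map between these two terms is induced by
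\[
H_{d-1}\big(P_m;H_1([B_m,B_m])\big)\longrightarrow H_{d-1}\big(P_m;H_1(B_m)\big),
\]
which is zero because the map of coefficients is zero. Thus the difference vanishes in $H_d(E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $\rho$ be the automorphism of $B_{m+1}*\langle a\rangle$ which sends $y$ to $yx_1$ and fixes the other basis elements. It fixes $a$ and $x_1$ and preserves $B_{m+1}$, so it normalizes $P_{m+1}$. It commutes with $\iota(P_m)$, since elements of $P_m$ fix $x_1$. On the other hand, $\theta_{m+1}=\nu(1,1)$ normalizes $P_{m+1}$ and commutes with $\nu_0(P_m)$. By Proposition~\ref{prop:two-embeddings}, every class $(\nu_0)_*\zeta=\iota_*\zeta$ is therefore fixed by both $\rho$ and $\theta_{m+1}$. Evaluating on the basis gives
\[
\theta_{m+1}^{-1}\,\rho\,\theta_{m+1}\,\rho^{-1}=\theta_1 ,
\]
so the class is fixed by $\theta_1$ as well.
\end{proof}

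Let $P_{m+1}^+$ be the preimage of $\Z x_{m+1}$ in $Q_{m+1}$. Then $\nu$ maps $P_m\times\Z$ to $P_{m+1}^+$.

\begin{corollary}\label{cor:lift}
For every $\zeta\in H_d(P_m)$, the class
\[
(t_1-1)\,\nu_*(\zeta\times[\Z])\in H_{d+1}(P_{m+1}^+)
\]
is in the image of $H_{d+1}(P_{m+1})$.
\end{corollary}

\begin{proof}
The extension $P_{m+1}\to P^+_{m+1}\to\Z$ has an exact Wang sequence
\[
H_{d+1}(P_{m+1})\longrightarrow H_{d+1}(P_{m+1}^+)\xrightarrow{\ \partial\ }H_d(P_{m+1}),
\]
which is natural for homomorphisms over $\Z$. Applying naturality to conjugation by $\theta_1$ shows that $\partial$ commutes with $t_1$. Applying it to $\nu$ shows that $\partial\nu_*(\zeta\times[\Z])=\pm(\nu_0)_*\zeta$. By Theorem~\ref{thm:vanishing}, the class in the statement is in the kernel of $\partial$.
\end{proof}

Iterating $\nu$ gives homomorphisms $Q_m\times\Z^{N-m}\to Q_N$. The group $P_2$ contains a copy of $\Z^2$, consisting of the automorphisms which fix $B_2$ and send $a$ to $w^iaw^j$. We thus obtain a homomorphism
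\[
\Z^N=\Z\times\Z\times\Z^{N-2}\longrightarrow Q_N,\qquad(i,j,k)\longmapsto\sigma_{i,j,k},
\]
where $k=(k_3,\ldots,k_N)$. Explicitly, put $h_2=w^j$ and $h_l=x_l^{k_l}h_{l-1}$ for $3\leq l\leq N$. Then $\sigma_{i,j,k}$ fixes $x_1$ and $x_2$, and
\begin{equation}\label{eq:sigma}
\sigma_{i,j,k}(x_l)=h_{l-1}^{-1}\,x_l\,h_{l-1}\quad(3\leq l\leq N),\qquad
\sigma_{i,j,k}(a)=w^i\,a\,h_N .
\end{equation}
The outer classes of these automorphisms lie in $\Gamma(K')$. Let
\[
T\in H_N(\Gamma(K'))
\]
be the image of $[\Z^N]$.

\begin{corollary}\label{cor:class}
The class $(t_1-1)^{N-2}\,T$ is in the image of $H_N(\IA_n)\to H_N(\Gamma(K'))$.
\end{corollary}

\begin{proof}
Let $Q_m'$ be the preimage in $Q_m$ of the span of $x_3,\ldots,x_m$. It contains $P_m$, and for $m\geq3$ it contains $P_m^+$. Iterating $\nu$ and passing to outer classes maps $Q_m'\times\Z^{N-m}$ to $\Gamma(K')$. Define
\[
e_m\colon H_m(Q_m')\longrightarrow H_N(\Gamma(K'))
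\]
by sending $\zeta$ to the image of $\zeta\times[\Z^{N-m}]$. The map $e_m$ commutes with $t_1$, because the homomorphism defining it extends to a homomorphism $Q_m\times\Z^{N-m}\to\Gamma(K)$ over $K$. By construction, $e_{m+1}\nu_*(\zeta\times[\Z])=e_m(\zeta)$.

Let $\zeta_2\in H_2(P_2)$ be the image of $[\Z^2]$, so that $e_2(\zeta_2)=T$. Corollary~\ref{cor:lift} provides successive classes $\zeta_m\in H_m(P_m)$ with
\[
e_{m+1}(\zeta_{m+1})=(t_1-1)\,e_m(\zeta_m).
\]
Then $e_N(\zeta_N)=(t_1-1)^{N-2}T$, and $P_N\leq\IA_n$.
\end{proof}

\section{Preliminary calculations}\label{sec:prelim}

To apply Theorem~\ref{thm:transfer} to $T$, we need to represent $T$ by a family of graphs and to know the period and the area on this family. The outcome is Proposition~\ref{prop:family}.

Let $R$ be the rose with vertex $o$ and two petals $x_1,x_2$ of length one. Let $\omega\colon\R\to R$ be the path of period one and constant speed which starts at $o$ and traverses $w=x_1x_2x_1^{-1}x_2^{-1}$ on $[0,1]$. Recording the signed distance travelled along each petal gives an embedding
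\[
\bar\omega\colon\R/\Z\longrightarrow\R^2 .
\]
It runs around the boundary of the unit square, passing through $(0,0)$, $(1,0)$, $(1,1)$ and $(0,1)$ at times $0$, $\frac14$, $\frac12$ and $\frac34$.

For $p,q\in\R$ and $\tau=(\tau_3,\ldots,\tau_N)\in\R^{N-2}$, we build a graph $G(p,q,\tau)$ from $R$, circles $S_3,\ldots,S_N$, each a copy of $\R/\Z$, and an edge $e$ of length one. Let $\lambda_2$ be the path along $\omega$ from time $0$ to time $q$. For $l=3,\ldots,N$ in turn, attach the point $0\in S_l$ to the end of $\lambda_{l-1}$, and let $\lambda_l$ be $\lambda_{l-1}$ followed by the path in $S_l$ covered by the segment from $0$ to $\tau_l$ in $\R$. Finally, let $e$ run from $\omega(p)$ to the end of $\lambda_N$. Writing $\omega_p$ for the path along $\omega$ from time $0$ to time $p$, we mark the graph by the identity on $x_1,x_2$ and by
\[
\mu(x_l)=\lambda_{l-1}\,S_l\,\lambda_{l-1}^{-1}\quad(3\leq l\leq N),\qquad
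\mu(a)=\omega_p\,e\,\lambda_N^{-1}.
\]
The parameter space $\R^N$ has a locally finite cover by closed convex polyhedra, each of which maps affinely to a closed cell of $\calX$. So we obtain a continuous map $G\colon\R^N\to\calX$.

\begin{proposition}\label{prop:family}
Let $M=(\R/\Z)^2\times\R^{N-2}$, with $K'=\Z^{N-2}$ acting by translation on the last factor. The family $G$ induces a $K'$-equivariant map $j\colon M\to Y$ with the following properties.
\begin{enumerate}
\item $j_*[M/K']=\pm T$.
\item $\varpi(j(p,q,\tau))=\big(\bar\omega(q)-\bar\omega(p),\ \tau\big)$.
\item $\psi(j(p,q,\tau))=p-q+\beta(p,q,\tau)$ in $\R/\Z$, for a continuous function $\beta\colon M\to\R$ with $\beta(p,p,0)=0$ for all $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Increasing one of the parameters by $1$ leaves the metric graph unchanged and replaces $\mu$ by $\mu\sigma$, where $\sigma$ is as follows. Basis elements which are not mentioned are fixed.
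\begin{itemize}
\item For $p$: $a\mapsto wa$.
\item For $q$: $a\mapsto aw^{-1}$, and $x_r\mapsto wx_rw^{-1}$ for $r\geq3$.
\item For $\tau_l$: $a\mapsto ax_l^{-1}$, and $x_r\mapsto x_lx_rx_l^{-1}$ for $r>l$.
\end{itemize}
Comparing with \eqref{eq:sigma}, we find that
\[
G\big((p,q,\tau)+(i,i',k)\big)=\sigma_{-i,i',k}\cdot G(p,q,\tau)
\]
for all $(i,i',k)\in\Z^N$. The automorphism $\sigma_{-i,i',k}$ acts on $H$ as $t^k$. So $G$ descends to an equivariant map $j\colon M\to Y$, and (1) holds.

The homology classes $x_1,\ldots,x_N$ are represented by the two petals and the circles $S_l$. These have length one and no edges in common, so they form an orthonormal basis of $K\otimes\R$. Hence $\varpi_l=-\langle a,x_l\rangle$. As a chain, $a=\omega_p+e-\lambda_N$, and (2) follows.

By \eqref{eq:area} and the list above, the real number $A_G(a)$ increases by $1$ when $p$ increases by $1$, and decreases by $1$ when $q$ increases by $1$. Therefore $A_G(a)-(p-q)$ is a continuous real-valued function on $M$. On the circle $\{p=q,\ \tau=0\}$ the period vanishes by (2), so by Proposition~\ref{prop:wall} this function takes integer values there. It is thus constant on that circle, and subtracting the constant gives $\beta$.
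\end{proof}

\section{Computation for the torus}\label{sec:torus}

We can now evaluate the operation on $T$.

\begin{theorem}\label{thm:torus}
The coefficient of $t_1^0t_2^0$ in $\Phi'(T)$ is $\pm1$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:transfer} and Proposition~\ref{prop:family}, the coefficient is, up to sign, the degree over $*$ of the map $f_1$ in the family
\[
f_s(p,q,\tau)=\big(\bar\omega_2(q)-\bar\omega_2(p),\ \tau,\ p-q+s\beta(p,q,\tau)\big),\qquad 0\leq s\leq1,
\]
defined on $M_+=\{(p,q,\tau)\in M\mid\bar\omega_1(q)>\bar\omega_1(p)\}$. Here $\bar\omega_1$ and $\bar\omega_2$ are the coordinates of $\bar\omega$.

We first check that the total preimage of $*$ is compact. The conditions
\[
\bar\omega_1(q)\geq\bar\omega_1(p),\qquad
\bar\omega_2(q)=\bar\omega_2(p),\qquad
\tau=0,\qquad
p-q+s\beta(p,q,\tau)=\tfrac12\ \text{ in }\R/\Z
\]
define a compact subset of $M\times[0,1]$. If equality held in the first condition at a point of this subset, then $p=q$ would follow from the injectivity of $\bar\omega$. The last condition would then fail, since $\beta(p,p,0)=0$. So this compact set lies in $M_+\times[0,1]$ and equals the total preimage of $*$. Hence $f_1$ and $f_0$ have the same degree over $*$.

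A solution of $f_0=*$ has $\tau=0$ and $p=q+\frac12$. Then $\bar\omega(p)$ and $\bar\omega(q)$ are opposite points of the square, so
\[
\bar\omega(q)-\bar\omega(p)=2\bar\omega(q)-(1,1).
\]
This is a positive multiple of $(1,0)$ exactly when $\bar\omega(q)=(1,\frac12)$. So the only solution is $(p,q,\tau)=(\frac78,\frac38,0)$. Near this point $\bar\omega(q)=(1,4q-1)$ and $\bar\omega(p)=(0,4-4p)$, and therefore
\[
f_0(p,q,\tau)=(4p+4q-5,\ \tau,\ p-q).
\]
This is a local homeomorphism, so the degree is $\pm1$.
\end{proof}

\section{Applications}\label{sec:applications}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:class}, there is a class $\tilde z\in H_N(\IA_n)$ whose image $z\in H_N(\IO_n)$ satisfies $i_*z=(t_1-1)^{N-2}T$. Theorem~\ref{thm:transfer} gives
\[
\varepsilon\Phi(z)=(t_1-1)^{N-2}\,\Phi'(T).
\]
The right-hand side is non-zero, by Theorem~\ref{thm:torus} and because $\Lambda'$ is a domain. Thus $\Phi(z)\neq0$. If $r\in\kk[K]$ satisfies $rz=0$, then $r\,\Phi(z)=0$ in the domain $\Lambda$, so $r=0$. Hence $z$ generates a free $\kk[K]$-module. The map $H_N(\IA_n)\to H_N(\IO_n)$ is $\kk[K]$-linear, so $\tilde z$ does too.
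\end{proof}

Every non-trivial transvection in $GL_n(\Z)$ is conjugate to some $t^v$ with $v\neq0$. So The\-o\-rem~\ref{thm:main} shows that no non-zero polynomial in such a transvection annihilates $H_{n-1}(\IA_n;\Q)$ or $H_{n-1}(\IO_n;\Q)$. In particular, these representations are not unions of finite-dimensional ones.

The failure of finiteness is inherited by a large class of subgroups, which includes all terms of the Andreadakis--Johnson filtration.

\begin{corollary}\label{cor:fp}
Let $n\geq3$, let $I$ be $\IA_n$ or $\IO_n$, and let $L$ be a subgroup of $I$ containing a term of the lower central series of $I$. Then over every field, $L$ has infinite-dimensional homology in some degree at most $n-1$. Consequently $L$ is not of type $\FP_{n-1}$ over any non-zero commutative ring, and it has no classifying space with finite $(n-1)$-skeleton. This applies in particular to $I$ itself.
\end{corollary}

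\begin{proof}
Write $\gamma_r$ for the terms of the lower central series of $I$, and put $L_r=L\gamma_r$. Then $L_1=I$, and $L_r=L$ for large $r$. Each $L_{r+1}$ is normal in $L_r$, and $L_r/L_{r+1}$ is a quotient of $\gamma_r/\gamma_{r+1}$. This group is finitely generated and abelian, since $I$ is finitely generated \cite{Magnus}.

If the homology of $L_{r+1}$ over a field is finite-dimensional in all degrees up to $n-1$, then the Hochschild--Serre spectral sequence shows that the same is true of $L_r$. So finite-dimensionality for $L$ would imply it for $I$, contradicting Theorem~\ref{thm:main}. Finally, a group of type $\FP_{n-1}$ over a ring is of type $\FP_{n-1}$ over each of its residue fields, and so has finite-dimensional homology over them up to degree $n-1$.
\end{proof}

For $\IA_n$ we obtain one further degree.

\begin{corollary}
For $n\geq3$, the vector space $H_n(\IA_n;\Q)$ is infinite-dimensional.
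\end{corollary}

\begin{proof}
Consider the extension $F\to\IA_n\to\IO_n$, with $F$ included as the inner automorphisms. The Johnson homomorphism
\[
\IA_n\longrightarrow\Hom\big(H,\textstyle\bigwedge^2H\big),\qquad
\sigma\longmapsto\big(x\mapsto[\sigma(x)x^{-1}]\big),
\]
sends conjugation by $g$ to the map $x\mapsto[g]\wedge x$. So $H_1(F;\Q)\to H_1(\IA_n;\Q)$ is injective, and $H^*(\IA_n;\Q)\to H^*(F;\Q)$ is surjective. The Leray--Hirsch theorem gives
\[
H^n(\IA_n;\Q)\cong H^n(\IO_n;\Q)\ \oplus\ \big(H^{n-1}(\IO_n;\Q)\otimes H^1(F;\Q)\big),
\]
and the second summand is infinite-dimensional by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
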